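# Dupin hypersurfaces with constant Lie curvatures: proof of the Cecil–Chi–Jensen conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a compact proper Dupin hypersurface in a sphere is Lie equivalent to an isoparametric hypersurface if and only if its Lie curvatures are constant. This was conjectured by Cecil, Chi and Jensen. We deduce it from a local theorem for three to six principal curvatures of arbitrary multiplicities, which also proves a conjecture of Cecil and Jensen.

## 1. Introduction

A hypersurface $M^n\subset S^{n+1}$ is *proper Dupin* if its distinct principal curvatures $\kappa_1,\dots,\kappa_g$ have constant multiplicities $m_1,\dots,m_g$ and each is constant along its own curvature distribution. This condition is invariant under Lie sphere transformations [P]. So are the *Lie curvatures*, the cross-ratios of the $\kappa_i$, introduced by Miyaoka [M2].

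Cecil and Ryan [CR2] conjectured in 1985 that every compact proper Dupin hypersurface is Lie equivalent to an isoparametric one. In the compact case $g\in\{1,2,3,4,6\}$ [T], and their conjecture holds for $g\le 3$ [CR1, M1]. It fails for $g=4$ and $g=6$ [PT, MO], but the counterexamples have nonconstant Lie curvatures. This led to two conjectures.

**Conjecture 1** (Cecil–Chi–Jensen, 2007; see [C2, Conjecture 6.2]). A compact connected proper Dupin hypersurface with $g=4$ or $6$ and constant Lie curvatures is Lie equivalent to an isoparametric hypersurface.

**Conjecture 2** (Cecil–Jensen [CJ2, p. 3]). The same holds, without compactness, for an irreducible connected proper Dupin hypersurface with $g=4$ and constant Lie curvature.

Here *reducible* means locally Lie equivalent to a tube, cylinder, cone or hypersurface of revolution over a Dupin hypersurface of lower dimension. By Pinkall's criterion [P; C1, Chapter 5], this happens exactly when some curvature sphere map takes values in a linear subspace of codimension at least two.

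**Previous results.**

- Cecil and Jensen proved the local statement for $g=3$ [CJ1].
- For $g=4$ with multiplicities $(m,1,m,1)$, Cecil, Chi and Jensen [CCJ2], extending [CJ2], proved Conjecture 1. They proved Conjecture 2 for these multiplicities when the cross-ratio is harmonic.
- Miyaoka proved Conjecture 1 under additional global conditions on intersections of curvature leaves [M2, M3], and recently under the assumption of constant mean curvature [M6].
- Li, Qing and Wang [LQW] treated the stronger hypotheses of constant Möbius or Laguerre curvatures.

We prove both conjectures in full.

**Theorem A.** *Let $M$ be a connected oriented proper Dupin hypersurface immersed in $S^{n+1}$, with constant Lie curvatures and $3\le g\le 6$. Then $M$ is either reducible or Lie equivalent to an open part of an isoparametric hypersurface.*

*The same holds for $g\ge7$ under the following generic condition:*

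$(*)$ *for each $i$, the numbers $1/(\kappa_i-\kappa_j)$, $j\ne i$, counted with multiplicities $m_j$, are not symmetric about their mean.*

**Corollary B.** *A compact connected proper Dupin hypersurface $M\subset S^{n+1}$ is Lie equivalent to an isoparametric hypersurface if and only if its Lie curvatures are constant.*

*Proof.* Necessity follows from Lie invariance, and the cases $g\le2$ are known. If $g\ge3$, then $g\le6$ by [T], and $M$ is irreducible by [CCJ2, Theorem 26]. By Theorem A, a Lie transform of $M$ is open in a connected isoparametric hypersurface. It is also closed. ∎

By the classification of isoparametric hypersurfaces, completed in [DN, M4, M5, CCJ1, Ch], these hypersurfaces are exactly the Lie images of the homogeneous and the Ozeki–Takeuchi–Ferus–Karcher–Münzner examples. Theorem A, together with [Mü, A, DN, M5], also gives a Lie-invariant form of the Dorfmeister–Neher–Miyaoka theorem.

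**Corollary C.** *An irreducible connected proper Dupin hypersurface with constant Lie curvatures cannot have $g=5$. If $g=6$, it is Lie equivalent to an open part of a homogeneous hypersurface of $S^7$ or $S^{13}$.*

We do not know whether $(*)$ can be dropped for $g\geq7$. This question concerns only noncompact hypersurfaces.

**Outline.** Constant Lie curvatures determine a frame up to scale, and a connection form $\omega$ for the scale (§2). In §3 we express $|d\omega|^2$, with positive weights, as a sum of leafwise Laplacians of certain functions $F_i$. On each curvature leaf, $F_i$ is a rational function. In §§4–5 we show that it has no complex poles and so is constant. Hence $d\omega=0$, and a reflection group argument finishes the proof (§6).

Our frame is the second order frame of Cecil and Jensen [CJ2]. The study of the linear family of focal shape operators along a leaf follows Münzner [Mü] and Miyaoka [M4]. Complex normal directions were used in the isoparametric setting in [CCJ1, Ch]. The use of Cartan's identity in §6 parallels [LQW].

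## 2. The frame

Let $V=\mathbb R^{n+2,2}$, with the first and last coordinates timelike. Lie sphere transformations are induced by $O(V)$. An immersion $f:M\to S^{n+1}$ with unit normal $\xi$ has as its Legendre lift the bundle of null planes
$$L=\operatorname{span}\{(1,f,0),(0,\xi,1)\}.$$
The $i$th curvature sphere is the line spanned by $\kappa_i(1,f,0)+(0,\xi,1)$. It is constant along the leaves of the curvature distribution $D_i$. We may assume that $M$ is simply connected.

Since the cross-ratios are constant and $g\geq3$, there are distinct constants $\lambda_1,\dots,\lambda_g$ and a frame $Y_0,Y_1$ of $L$ such that, with $Y(t)=Y_0+tY_1$, the curvature spheres are spanned by
$$K_i=Y(\lambda_i).$$
Given the $\lambda_i$, the frame is unique up to a common factor, which we call the *scale*.

Define a 1-form $\omega$ by $dK_i(X)=\omega(X)K_i$ for $X\in D_i$. A change of scale adds an exact form to $\omega$.

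For $X\in D_i$, the vector $dY_1(X)-\omega(X)Y_1\in L^\perp$ is congruent modulo $L$ to a nonzero multiple of $(0,df(X),0)$. We use $dY_1-\omega Y_1$ to identify $TM$ with a spacelike subbundle of $M\times V$. This gives a metric on $M$ for which the $D_i$ are orthogonal. Let $S$ be the endomorphism equal to $\lambda_i$ on $D_i$.

The bundle $TM^\perp$ has signature $(2,2)$ and contains $L$. Choose a complementary null plane bundle in it, with frame $Z_0,Z_1$, such that $Z(t)=Z_0+tZ_1$ satisfies $\langle Y(t),Z(t')\rangle=t-t'$. Then
$$
\begin{aligned}
dY(t)(X)&=\omega(X)Y(t)+(t-S)X,\\
dZ(t)(X)&=-\omega(X)Z(t)+\gamma(X)Y(t)+\Psi(t)X,
\end{aligned}\tag{1}
$$
where $\gamma$ is a 1-form and $\Psi(t)\in\operatorname{End}TM$ is affine in $t$.

The exterior derivative of $\langle dY(t),Z(t')\rangle=(t-t')\omega$ gives
$$(t-t')\,d\omega(X,X')=\langle\Psi(t')X,(t-S)X'\rangle-\langle\Psi(t')X',(t-S)X\rangle .$$
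Take $X\in D_j$, $X'\in D_k$ and $t=\lambda_j$. For $j=k$ we find $d\omega(X,X')=0$, and the equation then shows that the diagonal blocks of $\Psi$ are symmetric. For $j\neq k$ it determines the off-diagonal blocks. Thus
$$\Psi(t)X=P_jX+(t-\lambda_j)(P'_jX+\Sigma X),\qquad X\in D_j. \tag{2}$$
Here $P_j,P_j'$ are symmetric endomorphisms of $D_j$, and $\Sigma$ is the symmetric endomorphism with zero diagonal blocks given by
$$\langle\Sigma X,X'\rangle=\frac{d\omega(X,X')}{\lambda_k-\lambda_j},\qquad X\in D_j,\ X'\in D_k,\ j\ne k .$$
Under $Y\mapsto\varphi Y$, $Z\mapsto\varphi^{-1}Z$, these endomorphisms are all multiplied by $\varphi^{-2}$.

## 3. A sum formula

Fix $i$ and work locally, so that the leaves of $D_i$ are the connected fibres of a surjective submersion $\pi:M\to M_i$. Choose the scale so that $K=K_i$ is constant on these leaves. Then $\omega|_{D_i}=0$, and $K:M_i\to V$ is a spacelike immersion into the null cone.

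For a vector field $w$ along $M_i$ orthogonal to $K$ and $dK$, define the symmetric operator $B(w)$ on $TM_i$ by
$$\langle B(w)y,z\rangle=\langle dw(y),dK(z)\rangle .$$
It is tensorial in $w$, and $B(K)=I$. The vectors $w$ with $\operatorname{tr}B(w)=0$ form a Lorentzian bundle $W\to M_i$ of rank $m_i+2$. On $W$ put
$$Q(w,w')=\operatorname{tr}B(w)B(w').$$
We also write $Q$ for the endomorphism with $\langle Qw,w'\rangle=Q(w,w')$. **Along a leaf of $D_i$, the objects $W$, $B$ and $Q$ are constant.**

Identify $TM_i$ isometrically with $D_i^\perp$ by $\pi_*y\mapsto(\lambda_i-S)y$. By (1) and (2), $B(Y_1)=(\lambda_i-S)^{-1}$, and $B(Z(\lambda_i))$ is the compression to $D_i^\perp$ of
$$\Sigma+\bigoplus_{j\ne i}\Big(\frac{P_j}{\lambda_i-\lambda_j}+P_j'\Big). \tag{3}$$
Let $\mu_i$ and $c_i$ be the mean eigenvalues of these two operators. Then
$$\nu=Y_1-\mu_iK,\qquad \hat\nu=Z(\lambda_i)-c_iK$$
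are null vectors in $W$ with $\langle\nu,\hat\nu\rangle=1$. The eigenvalue of $B(\nu)$ on $D_j$ is the constant $\rho_{ij}=(\lambda_i-\lambda_j)^{-1}-\mu_i$. We have
$$\sum_{j\ne i}m_j\rho_{ij}=0,\qquad q_i:=Q(\nu,\nu)=\sum_{j\ne i}m_j\rho_{ij}^2>0, \tag{4}$$
where positivity uses $g\ge3$.

Let $X,X'$ be tangent to a leaf. Derivatives along the leaf of sections of $W$ remain in $W$. So (1) and (2) give $W=\mathbb R\nu\oplus D_i\oplus\mathbb R\hat\nu$ and
$$
\begin{gathered}
d\nu(X)=X,\qquad d\hat\nu(X)=P_iX,\\
dX'(X)=\nabla_XX'-\langle X,X'\rangle\hat\nu-\langle P_iX,X'\rangle\nu ,
\end{gathered}\tag{5}
$$
where $\nabla$ is the Levi-Civita connection of the leaf. Pairing the last equation with $Z_1$ gives
$$P_i'=\mu_iP_i+c_iI. \tag{6}$$

Set $F_i=Q(\nu,\hat\nu)$. Differentiating $Q(\nu,\nu)=q_i$ twice and $F_i$ once, using (5), yields
$$
\begin{gathered}
Q(\nu,X)=0,\qquad Q(X,X')=F_i\langle X,X'\rangle+q_i\langle P_iX,X'\rangle,\\
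dF_i(X)=Q(X,\hat\nu).
\end{gathered}\tag{7}
$$
One more differentiation shows that the leafwise Hessian of $F_i$ is $q_iP_i^2-Q(\hat\nu,\hat\nu)I$. Its trace is
$$\Delta_iF_i=q_i|P_i|^2-m_i\,|B(\hat\nu)|^2. \tag{8}$$
Also $Q\nu=F_i\nu+q_i\hat\nu$, so
$$F_i=\frac{\langle Q\nu,Q\nu\rangle}{2\,Q(\nu,\nu)}. \tag{9}$$

**Proposition 1.** *Let $p\in M$, and let the scales chosen for the different $i$ agree at $p$. Then, at $p$,*
$$\sum_i\Delta_iF_i=-\sum_{j\ne k}(n-m_j-m_k)\,|\Sigma_{jk}|^2, \tag{10}$$
*where $\Sigma_{jk}$ are the blocks of $\Sigma$. In particular, if each $F_i$ is constant on the leaves of $D_i$, then $d\omega=0$.*

*Proof.* By (3) and (6), the $j$th diagonal block of the operator $B_i(\hat\nu_i)$ is
$$-\rho_{ji}P_j+(c_j-c_i)I.$$
This operator is trace free, so
$$\sum_{j\ne i}\rho_{ji}\operatorname{tr}P_j=\sum_jm_j(c_j-c_i). \tag{11}$$
The diagonal blocks contribute to $\sum_im_i|B_i(\hat\nu_i)|^2$ the amount
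$$\sum_jq_j|P_j|^2+2\sum_{i\ne j}m_i\rho_{ji}(c_i-c_j)\operatorname{tr}P_j+\sum_{i,j}m_im_j(c_i-c_j)^2 .$$
In the middle sum, the terms containing $c_j$ add up to zero by (4). By (11), the remaining terms give
$$2\sum_{i,j}m_im_jc_i(c_j-c_i)=-\sum_{i,j}m_im_j(c_i-c_j)^2 .$$
Thus the diagonal blocks contribute exactly $\sum_jq_j|P_j|^2$. The off-diagonal block $\Sigma_{jk}$ occurs for each $i\ne j,k$, with total weight $n-m_j-m_k>0$. Now sum (8) over $i$. ∎

## 4. An algebraic proposition

Let $\mathcal O=\mathbb C[[x]]$ and $\delta=2x\,d/dx$. Fix $a,b\in\mathbb C$ with $ab(a-b)\neq0$, and put
$$\Phi(t)=t(t^2-ax)(t^2-bx).$$
A *lattice* is a free $\mathcal O$-module of finite rank with an endomorphism $B$ satisfying $\Phi(B)=0$. Equivalently, it is a maximal Cohen–Macaulay module over $\mathbb C[[x,t]]/(\Phi)$, with $t$ acting as $B$. Eigenvalues and eigenvectors are taken over the field of Puiseux series, where $B$ is diagonalizable.

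Put $\varkappa=(a+b)/(2ab)$, $c^{-2}=(ab)^{-1}-\varkappa^2\neq0$ and $s=c(x-\varkappa t^2)$. Then $\Phi$ is a constant multiple of $t(s^2+t^4)$, the simple curve singularity of type $D_6$. We use the classification of its modules ([GK]; [Y, (9.12)]):

> There are finitely many indecomposable lattices up to isomorphism. Each is the cokernel of a $1\times1$ or $2\times2$ matrix over $\mathbb C[[s,t]]$ whose determinant divides $\Phi$, with the single exception
> $$N=\operatorname{coker}\ t\begin{pmatrix}s&t\\ t^3&-s\end{pmatrix}.$$

The determinant of such a matrix is, up to a unit, the characteristic polynomial of $B$ on its cokernel. Hence every indecomposable lattice other than $N$ has simple spectrum.

If $g_1,g_2$ are the given generators of $N$, then $v=cg_2$ and $w=g_1+\varkappa tv$ give the presentation
$$N=\big\langle v,w\ \big|\ t^2w=xtv,\quad t^4v=(a+b)xt^2v-abx\,tw\big\rangle. \tag{12}$$
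In particular, $t^4=0$ and $t^3\ne0$ on $N/xN$.

Give $\Lambda=\mathcal O^r$ the standard symmetric bilinear form, and identify vectors with covectors.

**Proposition 2.** *Let $B\ne0$ be a symmetric endomorphism of $\Lambda$ with $\Phi(B)=0$. Suppose that $\delta B=B+[h,B]$ for some $h\in\mathfrak{so}(\Lambda)$. Let $X\mapsto A_X$ be an $\mathcal O$-linear map $\Lambda\to\mathfrak{so}(\Lambda)$, and let $\omega\in x^{-1}\Lambda$ satisfy $B\omega\in\Lambda$. Put*
$$\Gamma_Xy=A_Xy+\langle X,y\rangle\omega-\omega(y)X-\omega(X)hy .$$
*If $\alpha(X,y,z)=\langle[\Gamma_X,B]y,z\rangle$ is totally symmetric, then $\omega\in\Lambda$.*

*Proof.* Write $\operatorname{Res}$ for the coefficient of $x^{-1}$, and let $\beta=\operatorname{Res}\omega\in\Lambda/x\Lambda$. Modulo $x$ we have $B\beta=0$ and $[h,B]=-B$. Hence, for $X,y,z\in\Lambda$,
$$\operatorname{Res}\langle\Gamma_Xy,z\rangle=\langle X,y\rangle\beta(z)-\langle X,z\rangle\beta(y)-\beta(X)\langle hy,z\rangle, \tag{13}$$
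$$\operatorname{Res}\alpha(X,y,z)=\beta(X)\langle By,z\rangle+\beta(y)\langle BX,z\rangle+\beta(z)\langle BX,y\rangle, \tag{14}$$
with the right sides evaluated at $x=0$.

If $y,z$ are eigenvectors with eigenvalues $t_1,t_2$, then
$$\alpha(X,y,z)=(t_1-t_2)\langle\Gamma_Xy,z\rangle. \tag{15}$$
By symmetry, **$\alpha$ vanishes whenever two of its arguments lie in the same eigenspace.**

The operator $\mathcal D=\delta-h$ is compatible with the bilinear form. It preserves each eigenspace, because $[\mathcal D,B]=B$ and $\delta t_1=t_1$ for every eigenvalue $t_1$.

*Step 1: $\beta$ annihilates $\Lambda_0=\ker B$.* Let $z\in\Lambda_0$. By (15), the map $X\mapsto x\Gamma_Xz$ preserves $\Lambda_0$ and induces a trace-free endomorphism of $\Lambda/\Lambda_0$. This quotient is free of rank $d\geq2$, since the nonzero eigenvalues occur in conjugate pairs.

As $\mathcal Dz\in\Lambda_0$ and $\delta z\in x\Lambda$, we have $hz\in\Lambda_0+x\Lambda$. So modulo $x$ our endomorphism is induced by
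$$X\mapsto\langle X,z\rangle\beta-\beta(z)X .$$
The first term induces either the zero map or a rank one map of trace $\beta(z)$. Therefore $d\,\beta(z)=0$ or $(d-1)\beta(z)=0$. In both cases $\beta(z)=0$.

*Step 2: orthogonal decomposition.* Split $\Lambda$ into mutually orthogonal $B$-invariant summands that cannot be split further in this way. We claim that each summand $\Lambda'$ is either an indecomposable lattice or a sum $U\oplus U'$ of two isotropic, mutually dual, indecomposable lattices.

Let $\varphi$ be an endomorphism of $\Lambda'$ commuting with $B$. By Hensel's lemma, $\Lambda'=\bigoplus\Lambda'_\epsilon$ according to the eigenvalues $\epsilon$ of $\varphi(0)$. If $\varphi$ is symmetric, this sum is orthogonal, so there is only one eigenvalue.

If $\varphi$ is skew, then $\Lambda'_\epsilon\perp\Lambda'_{\epsilon'}$ unless $\epsilon+\epsilon'=0$. A nonzero eigenvalue therefore gives $\Lambda'=\Lambda'_\epsilon\oplus\Lambda'_{-\epsilon}$, with both terms isotropic. They are indecomposable, since a splitting of one and the dual splitting of the other would split $\Lambda'$ orthogonally.

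In the remaining case, every skew $\varphi$ is nilpotent modulo $x$. Let $\varphi$ be an idempotent, let $\epsilon$ be the eigenvalue of its symmetric part at $x=0$, and let $r'=\operatorname{rank}\Lambda'$. Then $\operatorname{tr}\varphi=\operatorname{tr}\varphi^2$ gives $r'\epsilon=r'\epsilon^2$. So $\varphi$ has rank $0$ or $r'$. This proves the claim.

It remains to show that $\beta$ annihilates each $\Lambda'$. On a lattice of rank one $B=0$, and Step 1 applies. Since $U$ and $U'$ have the same spectrum, three cases are left.

*Step 3: $\Lambda'$ has simple spectrum and rank $d\ge2$.* Let $\Pi$ be the orthogonal projection onto $\Lambda'$, and let $e_j$ be an orthonormal eigenbasis of $\Lambda'$, with eigenvalues $t_j$. By (15), $\Pi\sum_j\Gamma_{e_j}e_j=0$. This contraction can be computed in an orthonormal $\mathcal O$-basis, so (13) gives
$$\Pi h\,\Pi\beta=(d-1)\Pi\beta \pmod x.$$

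In that basis $\Pi\mathcal D=\delta-h'$ on $\Lambda'$, where $h'$ is skew and $h'\equiv\Pi h \pmod x$. This operator preserves the eigenlines and the form, so it annihilates each $e_j$. Since
$$e_j\otimes e_j=\prod_{k\ne j}\frac{B-t_k}{t_j-t_k},$$
the entries of $e_j$ have order at least $-(d-1)/4$ in $x$.

Suppose that $d-1$ is an eigenvalue of $h'(0)$, and let $l$ be its largest eigenvalue in $d-1+2\mathbb Z$. The Frobenius recursion gives a nonzero solution $y\in x^{l/2}\Lambda'$ of $\delta y=h'y$. Each $\langle y,e_j\rangle$ is killed by $\delta$ and has positive order, so it is zero. This is impossible. Hence $\Pi\beta=0$.

*Step 4: $\Lambda'=U\oplus U'$, where $U$ has simple spectrum and rank $d\ge2$.* Let $u_j$ be an eigenbasis of $U$ and $u^j$ the dual eigenbasis of $U'$. By (15) and the skewness of $\Gamma$,
$$\sum_j\langle\Gamma_{u^j}u_j,z\rangle=0\qquad(z\in U).$$
Again we may compute the contraction in dual $\mathcal O$-bases.

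We have $\langle\mathcal Du_j,u_k\rangle=0$ for all $j,k$, because $\mathcal D$ preserves eigenspaces and $\langle u_j,u_j\rangle=0$. Thus $\langle\mathcal Dy,z\rangle=0$ for $y,z\in U$, and so $\langle hy,z\rangle\equiv0 \pmod x$. Now (13) gives $(d-1)\beta(z)=0$. The same argument applies to $U'$.

*Step 5: $\Lambda'\cong N$ or $N\oplus N$.* Consider the complex vector space of pairs $(v,w)$ in $\Lambda'$ with $B^2w=xBv$. By (12), the entries of these pairs generate $\Lambda'$ over $\mathcal O[B]$. Put
$$\theta=\langle B^3v,v\rangle|_{x=0}.$$
Modulo $x$, the symmetric form $\langle B^3\cdot,\cdot\rangle$ is nonzero on $\Lambda'$, and its radical contains $B\Lambda'$ and all the $w$'s. So $\theta$ is a nonzero quadratic form on the space of pairs. Since $B\beta=0$, it suffices to prove $\beta(v)=\beta(w)=0$ for pairs with $\theta\ne0$.

Write $v=v_0+v'$, where $v_0$ is the component in the zero eigenspace. Then $w=w_0+xB^{-1}v'$ with $Bw_0=0$, and
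$$u:=xv_0=xv-Bw\in\Lambda.$$
Put $\sigma_1=(a+b)x$ and $\sigma_2=abx^2$. We claim that
$$2\alpha(w,v,B^2v)+\alpha(w,Bv,Bv)+2\alpha(Bw,Bv,v)-\sigma_1\alpha(w,v,v)-\tfrac{ab}3\alpha(w,w,w)=0, \tag{16}$$
$$\alpha(B^2v,v,v)+\alpha(Bv,Bv,v)-\tfrac{\sigma_1}3\alpha(v,v,v)+ab\,\langle\Gamma_wu,v\rangle=0. \tag{17}$$

To check these, expand in eigencomponents. Let $v_1,v_2,v_3$ be components of $v$ with distinct nonzero eigenvalues $t_1,t_2,t_3$. Either $t_1+t_2=0$, or $t_1^2+t_2^2=\sigma_1$ and $t_1^2t_2^2=\sigma_2$. In both cases
$$t_1^2+t_1t_2+t_2^2-\sigma_1=\frac{\sigma_2}{t_1t_2}. \tag{18}$$
The terms of (16) have the following coefficients, where (18) is used in the last row.

| Term | Coefficient |
|---|---|
| $\alpha(w_0,v_1,v_2)$ | $2\big(t_1^2+t_1t_2+t_2^2-\sigma_1-\sigma_2/(t_1t_2)\big)$ |
| $\alpha(v_0,v_1,v_2)$ | $2x(t_1+t_2)(t_1^2+t_2^2-\sigma_1)/(t_1t_2)$ |
| $\alpha(v_1,v_2,v_3)$ | $4x\big(t_1+t_2+t_3+\sigma_2/(t_1t_2t_3)\big)$ |

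All three vanish. The last is $4x$ times the sum of the four nonzero roots of $\Phi$. This proves (16).

In the first three terms of (17), the coefficient of $\alpha(v_1,v_2,v_3)$ is $2(\sum t_j^2+\sum_{j<k}t_jt_k-\sigma_1)=0$. The coefficient of $\alpha(v_0,v_1,v_2)$ is $2\sigma_2/(t_1t_2)$. These three terms therefore add up to $\sigma_2\,\alpha(v_0,B^{-1}v',B^{-1}v')$. On the other hand, skewness and (15) give
$$\langle\Gamma_wu,v\rangle=x\langle\Gamma_wv_0,v'\rangle=-x^2\alpha(B^{-1}v',v_0,B^{-1}v').$$
This proves (17).

From $\sigma_2B^{-1}v'=-B^3v+\sigma_1Bv$ we obtain, modulo $x$,
$$ab\,\langle Bw,w\rangle=-\theta,\qquad ab\,\langle u,w\rangle=\theta .$$
Also $B^2w=0$ and $\beta(u)=0$ modulo $x$. By (13) and (14), the residues of (16) and (17) give
$$4\theta\beta(w)=0,\qquad 4\theta\beta(v)-ab\,\beta(w)\langle hu,v\rangle=0 .$$
Thus $\beta(w)=\beta(v)=0$. ∎

The next lemma will supply $h$ and $A$.

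**Lemma 3.** *Let $B_\zeta$ be symmetric $r\times r$ matrices over $\mathcal O$ with $\Phi(B_\zeta)=0$, whose Taylor coefficients depend smoothly on a point $\zeta$ of a manifold. Then, for a dense set of $\zeta$, the matrix $\delta B_\zeta-B_\zeta$ and all first derivatives of $B_\zeta$ in $\zeta$ lie in $[\mathfrak{so}_r(\mathcal O),B_\zeta]$.*

*Proof.* Enlarge the family to $B_{\zeta,\tau}(x)=\tau^{-1}B_\zeta(\tau^2x)$, $\tau>0$. These matrices are also annihilated by $\Phi$, so they lie in finitely many $GL_r(\mathcal O)$-conjugacy classes.

Modulo $x^k$ they lie in finitely many orbits of the algebraic group $GL_r(\mathcal O/x^k)$. Orbits are locally closed submanifolds, so the interiors of their preimages form an open dense set of parameters. On that set, every first derivative of $B=B_{\zeta,\tau}$ lies in
$$[\mathfrak{gl}_r(\mathcal O),B]+x^k\mathfrak{gl}_r(\mathcal O).$$
By Baire's theorem this holds for all $k$ on a dense set. There, by Krull's intersection theorem, each derivative equals $[A,B]$ for some $A\in\mathfrak{gl}_r(\mathcal O)$. As the derivative is symmetric, we may replace $A$ by its skew part.

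Finally, $\tau\partial_\tau B=\delta B-B$, and the substitution $x\mapsto x/\tau^2$ transfers the conclusion to $\tau=1$. ∎

## 5. The functions $F_i$ are constant on leaves

**Proposition 4.** *Under the hypotheses of Theorem A, each $F_i$ is constant on the leaves of $D_i$.*

*Proof.* We use the notation of §3.

*Step 1: equations on $M_i$.* For a section $w$ of $W$, write
$$dw=\nabla w+dK\circ B(w)+C(w)K .$$
Here $\nabla$ is a metric connection on $W$, with curvature $R^\perp$, and $C(w)$ is a 1-form, linear in $w$. Pairing $d^2w=0$ with $dK$ shows that
$$\langle(\nabla_XB)(w)y,z\rangle+C(w)(y)\langle X,z\rangle+C(w)(z)\langle X,y\rangle \tag{19}$$
is totally symmetric in $X,y,z\in TM_i$. Pairing it with $w'\in W$ gives
$$\langle R^\perp(y,z)w,w'\rangle=\langle[B(w),B(w')]y,z\rangle. \tag{20}$$

Let $\mathcal C\to M_i$ be the bundle of nonzero null vectors in $W\otimes\mathbb C$. Extend all tensors complex linearly, and define on $\mathcal C$
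$$x(w)=\frac{Q(w,w)}{q_i},\qquad \omega_w=-\frac{(\nabla Q)(w,w)}{2\,Q(w,w)} .$$
For $y\in D_j$ with $j\ne i$, equation (1) gives
$$d\nu(y)=\omega(y)\nu+\rho_{ij}\,dK(y)-\rho_{ij}\,\omega(y)K .$$
Thus $\nabla_y\nu=\omega(y)\nu$. Differentiating $Q(\nu,\nu)=q_i$ then gives $\omega(y)=\omega_\nu(\pi_*y)$. The $K$-component shows that
$$C(w)=-B(w)\,\omega_w \tag{21}$$
for $w=\nu$.

As we move along a leaf, the positive multiples of $\nu$ fill an open subset of the real null cone of $W$. This subset is Zariski dense in the complex cone, which is irreducible since $\operatorname{rank}W\ge3$. So (21) holds on $\mathcal C$ wherever $x\neq0$.

*Step 2: the set*
$$\mathcal Z=\{w\in\mathcal C:\ Q(w,w)=0,\ \langle Qw,Qw\rangle\ne0\}$$
*is empty.*

Suppose not. At $w\in\mathcal Z$, the vector $Qw$ is tangent to the cone and $dx(Qw)\ne0$. Near such a point, $\mathcal C$ therefore has coordinates $(p,u,x)$, where $p\in M_i$ and $(u,x)$ are holomorphic coordinates on the fibres, depending smoothly on $p$. In these coordinates $\mathcal Z=\{x=0\}$.

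Let $\varepsilon_k$ denote the $k$th elementary symmetric function of the eigenvalues. By Zariski density,
$$\varepsilon_k(B(w))^2=\varepsilon_k(B(\nu))^2\,x(w)^k$$
on $\mathcal C$. Since $x$ has a simple zero, the constants $\varepsilon_k(B(\nu))$ vanish for odd $k$. So the $\rho_{ij}$, with their multiplicities, are symmetric about $0$. This contradicts $(*)$ if that condition is assumed.

Hence we may suppose $g\le6$. There are then at most five distinct $\rho_{ij}$, and they lie among $0,\pm\sqrt a,\pm\sqrt b$ for some distinct $a,b>0$. For real $w$ the operator $B(w)$ is diagonalizable. Zariski density now gives $\Phi(B(w))=0$ on $\mathcal C$.

Choose an orthonormal frame of $TM_i$ and expand $B$ in $x$, with parameters $\zeta=(p,u)$. Fix $\zeta$ as in Lemma 3. Then $\delta B=B+[h,B]$ with $h$ skew.

Let $\widehat X$ be the horizontal lift to $\mathcal C$ of $X\in TM_i$. Since parallel transport is complex linear, $\widehat X$ acts on fibrewise holomorphic functions as a combination of $\partial_p,\partial_u,\partial_x$ with fibrewise holomorphic coefficients. The coefficient of $\partial_x$ is $\widehat X(x)=-2x\,\omega_w(X)$. By Lemma 3, the derivatives of $B$ in $p$ and $u$ are commutators of skew matrices with $B$. So is the term coming from the Levi-Civita connection of $M_i$. Hence
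$$(\nabla_XB)(w)=[A_X,B]-\omega_w(X)\,\delta B$$
for skew matrices $A_X$ over $\mathcal O$. We choose these on a basis and extend $\mathcal O$-linearly in $X$.

Form $\Gamma$ and $\alpha$ as in Proposition 2, with $\omega=\omega_w$. Substituting $[h,B]=\delta B-B$ gives
$$
\begin{aligned}
\alpha(X,y,z)={}&\langle(\nabla_XB)(w)y,z\rangle-\omega(By)\langle X,z\rangle-\omega(Bz)\langle X,y\rangle\\
&+\omega(X)\langle By,z\rangle+\omega(y)\langle BX,z\rangle+\omega(z)\langle BX,y\rangle .
\end{aligned}
$$
By (21), the first line is (19). So $\alpha$ is totally symmetric. Moreover $\omega$ has at most a simple pole, $B\omega=-C$ is regular, and $B\neq0$ because $\operatorname{tr}B^2=q_ix$. Proposition 2 shows that $\omega$ is regular.

Thus $(\nabla Q)(w,w)=0$ at a dense set of points $w\in\mathcal Z$, and by continuity at all of them. This says that horizontal vector fields are tangent to $\mathcal Z$. Their brackets are then tangent to $\mathcal Z$ as well, so
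$$\langle R^\perp(y,z)w,Qw\rangle=0\qquad(w\in\mathcal Z).$$
By (20), $B(w)$ commutes with $B(Qw)$. But $B(w)^5=0$ on $\mathcal Z$, so their product is nilpotent. Therefore
$$0=\operatorname{tr}B(w)B(Qw)=\langle Qw,Qw\rangle,$$
contrary to the definition of $\mathcal Z$.

*Step 3: conclusion.* Fix a leaf. By (9), $F_i$ is the restriction of the rational function $\langle Qw,Qw\rangle/(2Q(w,w))$ on the complex projective quadric of $W$. We show that this function has no poles.

Let $w(u)$ be a local holomorphic section of the cone over the quadric. Put $\varphi=Q(w,w)$ and $G_{kl}=\langle\partial_kw,\partial_lw\rangle$. Let $\hat w$ be the null vector orthogonal to the $\partial_kw$ with $\langle w,\hat w\rangle=1$. Expanding $Qw$ in the frame $w,\partial_kw,\hat w$ gives
$$\langle Qw,Qw\rangle=2\varphi\,Q(w,\hat w)+\tfrac14\sum G^{kl}\,\partial_k\varphi\,\partial_l\varphi .$$
Along a component of $\{\varphi=0\}$ of multiplicity $d\ge2$, the right side vanishes to order at least $\min(d,2d-2)=d$. Along a component of multiplicity one, it vanishes by Step 2. So the rational function is holomorphic on a compact connected complex manifold, and is constant. ∎

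## 6. Proof of Theorem A

By Propositions 1 and 4, $d\omega=0$. Choose the scale on $M$ so that $\omega=0$. This scale is admissible in §3 for every $i$, and $Y_1:M\to V$ is an isometric immersion.

### 6.1. Curvature normals

Since $\Sigma=0$, the second fundamental form of $Y_1$ satisfies $\mathrm{II}(D_i,D_j)=0$ for $i\ne j$. By (5), each $D_i$ is totally geodesic, and on $D_i$
$$\mathrm{II}(X,X')=-\langle X,X'\rangle\hat\nu_i-\langle P_iX,X'\rangle\nu_i .$$
All shape operators therefore commute, and the normal bundle is flat.

Along $D_i$, the normal fields $\nu_i,\hat\nu_i$ are parallel by (5). So is $P_i$, as one sees by differentiating the second equation in (7) and using $Q(X,\nu)=Q(X,\hat\nu)=0$. Hence $\nabla\mathrm{II}$ vanishes on $D_i\times D_i\times D_i$. Since $D_i$ is totally geodesic, also $(\nabla_X\mathrm{II})(X',y)=0$ for $X,X'\in D_i$ and $y\perp D_i$. By the Codazzi equation, $\nabla\mathrm{II}$ vanishes whenever two arguments lie in the same $D_i$.

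It follows that the shape operator of a parallel normal field, restricted to $D_i$, is parallel for the induced connection on $D_i$. So its eigenvalues are constant. We obtain a refinement $TM=\bigoplus E_a$ of $\bigoplus D_i$ and distinct parallel normal fields $\eta_a$ such that
$$\mathrm{II}(X,y)=\langle X,y\rangle\eta_a\qquad(X\in E_a).$$
We regard the $\eta_a$ as points in the space of parallel normal fields, which has signature $(2,2)$. Write $d_a=\dim E_a$, and $\lambda_a=\lambda_i$ when $E_a\subset D_i$. By (1),
$$\langle\eta_a,Y(t)\rangle=\lambda_a-t. \tag{22}$$

For sections $X,y,z$ of $E_a,E_b,E_c$ we have
$$(\nabla_X\mathrm{II})(y,z)=\langle\nabla_Xy,z\rangle(\eta_b-\eta_c). \tag{23}$$
Call $\{a,b,c\}$ *linked* if this is not identically zero. In that case $\lambda_a,\lambda_b,\lambda_c$ are distinct, and the symmetry of (23) shows that $\eta_a,\eta_b,\eta_c$ lie on an affine line.

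Put $T=\langle\nabla\mathrm{II},Y_0\rangle$, so that $T(X,y,z)=(\lambda_b-\lambda_c)\langle\nabla_Xy,z\rangle$. For unit fields $X\in E_a$ and $y\in E_b$ with $a\ne b$, the Gauss equation and (23) give
$$
\langle\eta_a,\eta_b\rangle=\langle\nabla_Xy,\nabla_yX\rangle-\langle\nabla_{[X,y]}y,X\rangle
=2\sum_{c}\sum_z\frac{T(X,y,z)^2}{(\lambda_a-\lambda_c)(\lambda_b-\lambda_c)} . \tag{24}
$$
Here $c$ runs over the indices with $\{a,b,c\}$ linked, and $z$ over an orthonormal basis of $E_c$. In particular, $\eta_a\perp\eta_b$ unless $a$ and $b$ belong to a common linked triple.

### 6.2. One affine line

Let $\ell$ be the affine line of a linked triple, and let $I$ be the union of all linked triples on $\ell$. By (22), $\ell$ spans a plane $H$, and $\lambda$ is an affine coordinate on $\ell$. We claim that $H$ is positive definite.

Fix $a\in I$. Multiply (24) by $(\lambda_a-\lambda_b)^{-k}$ for $k=1,2$, sum over orthonormal bases and over $b\in I\setminus\{a\}$, and symmetrize in $b,c$. This gives
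$$\sum_bd_b\frac{\langle\eta_a,\eta_b\rangle}{\lambda_a-\lambda_b}=0, \tag{25}$$
$$d_a\sum_bd_b\frac{\langle\eta_a,\eta_b\rangle}{(\lambda_a-\lambda_b)^2}=\sum_{b,c}\frac{|T_{abc}|^2}{(\lambda_a-\lambda_b)^2(\lambda_a-\lambda_c)^2}>0, \tag{26}$$
where $T_{abc}$ is the restriction of $T$ to $E_a\times E_b\times E_c$.

Put $s_k=\sum_bd_b(\lambda_a-\lambda_b)^{-k}$. Since $\eta_b$ is affine in $\lambda_b$, (25) and (26) imply
$$(s_2-s_1^2/s_0)\langle\eta_a,\eta_a\rangle>0.$$
By the Cauchy–Schwarz inequality, $\langle\eta_a,\eta_a\rangle>0$.

Suppose that $H$ is not positive definite. Then its form is $\varphi\otimes\chi+\chi\otimes\varphi$ for real linear forms $\varphi,\chi$, and $k_b=\chi(\eta_b)/\varphi(\eta_b)$ is positive for all $b\in I$. Choose a linear form $\psi$ independent of $\varphi$, and put $u_b=\psi(\eta_b)/\varphi(\eta_b)$. Alternating forms on a plane are proportional, so $\lambda_a-\lambda_b$ is a fixed nonzero multiple of $\varphi(\eta_a)\varphi(\eta_b)(u_a-u_b)$. Equation (25) becomes
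$$\sum_bd_b\frac{k_a+k_b}{u_a-u_b}=0 .$$
This is impossible when $u_a$ is largest, and the claim follows.

By (23), $E_I=\bigoplus_{a\in I}E_a$ is totally geodesic, and the Euclidean space $E_I\oplus H$ is constant along its leaves. Let $\eta\in H$ satisfy $\langle\eta,\eta_a\rangle=1$ for $a\in I$. Then $Y_1+\eta$ is also constant along these leaves.

Each leaf is therefore an isoparametric hypersurface of a round sphere, with curvature normals $\eta_a$, $a\in I$. By Münzner [Mü], its principal curvatures, after scaling the radius to $1$, have the form $\cot(\theta+k\pi/|I|)$. So the lines $\mathbb R\eta_a$ are equally spaced in $H$, and reflection in any $\eta_a^\perp$, $a\in I$, permutes them.

### 6.3. Conclusion

**Case 1: some index $a$ belongs to no linked triple.** By (23), $E_a$ is parallel. By (24), $\eta_a\perp\eta_b$ for $b\ne a$. Hence $E_a\oplus\mathbb R\eta_a$ is a constant subspace of $V$, of dimension at least two. If $E_a\subset D_i$, then $K_i$ is orthogonal to this subspace by (22). By Pinkall's criterion, $M$ is reducible.

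**Case 2: every index belongs to a linked triple.** Then all the $\eta_a$ are spacelike. Any two of them are orthogonal or belong to a common set $I$ as in §6.2. So the reflections in the $\eta_a^\perp$ permute the finitely many vectors $\pm\eta_b/|\eta_b|$. They generate a finite group on the span $H'$ of these vectors.

Choose a Euclidean product $(\cdot,\cdot)$ on $H'$ invariant under this group, and write $\langle\cdot,\cdot\rangle=(J\cdot,\cdot)$. Each reflection is orthogonal for both forms, so $\eta_a$ is an eigenvector of $J$ with eigenvalue $\langle\eta_a,\eta_a\rangle/(\eta_a,\eta_a)>0$. Thus $H'$ is positive definite. As the normal space has signature $(2,2)$, we get $\dim H'=2$.

The bundle $TM\oplus H'$ is closed under differentiation, so it is a constant Euclidean subspace of $V$ of dimension $n+2$. After a Lie sphere transformation, it is the standard $\mathbb R^{n+2}$.

The differentials $dY_0,dY_1$ take values in this subspace. Hence the projections of $Y_0,Y_1$ to the complementary timelike plane are constant. They are independent, because $L$ is null. Consequently two *constant* linear combinations of $Y_0,Y_1$ have the form $(1,f,0)$ and $(0,\xi,1)$. After a rotation of the timelike plane, the first of these is not a curvature sphere.

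By (1), $df$ and $d\xi$ are constant multiples of the identity on each $D_i$, and the multiples for $df$ are nonzero. So $f$ is an immersion into $S^{n+1}$ with unit normal $\xi$ and constant principal curvatures. By [Mü], it parametrizes an open part of a compact isoparametric hypersurface. This proves Theorem A. ∎
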